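# Pfister's conjecture on the u-invariant of function fields over ℝ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every field of transcendence degree d over ℝ has Elman–Lam u-invariant at most 2^d. In particular u(ℝ(x₁,…,x_d)) = 2^d for all d ≥ 1. For formally real fields the bound was known only for d ≤ 2.

## 1. Introduction

A nondegenerate quadratic form over a field K is *torsion* if some multiple of it is hyperbolic. By Pfister's local–global principle, this means that its signature vanishes at every ordering of K. The invariant u(K) is the supremum of the dimensions of anisotropic torsion forms.

Pfister conjectured that u(K) ≤ 2^d when K has transcendence degree d over ℝ ([Pf, Conjecture 2], [La, XIII, Question 6.5], [Be, Conjecture 0.11]). The best previous results are these.

- The case d ≤ 1 is classical (Witt, Elman–Lam), and Benoist proved the case d = 2 [Be].
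- Beraldo recently proved Lang's conjecture that *nonreal* function fields over ℝ are C_d [Br]. This settles the case where K has no ordering. His proof starts from an expression of −1 as a sum of squares.
- For formally real K and d ≥ 3, the best general bounds known to me have the form 2^{d+2} − O(d) and go back to Elman and Lam [EL].

**Theorem 1.** *Let K have transcendence degree d over ℝ. Every torsion form over K of dimension greater than 2^d is isotropic. If K is finitely generated and d ≥ 1, then u(K) = 2^d.*

This is new for formally real K and every d ≥ 3, already for ℝ(x,y,z). Pfister also asked the question over arbitrary real closed fields. I do not settle that version, but §7 proves the following.

**Proposition 2.** *If K has transcendence degree d over any real closed field, then u(K) ≤ 2^{d+1}.*

### Method

The strategy resembles that of De Nittis and Gomi's classification of "Quaternionic" bundles [DG, §§2.5, 4.2], although none of their theorems is used. They solve an equivariant problem first on the fixed locus, where the symmetry pairs off basis vectors and supplies a section. They then extend over the free part, which is possible because the remaining choices form a bundle with highly connected fibre SU(2).

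Here the involution is complex conjugation on the base of a pencil. The fibre is the space of isotropic vectors of large degree on a member of the pencil. We prove that this space is rationally connected. We then construct a section over the fixed circle, using the pairing of positive and negative directions in a torsion form. The extension over the free part is supplied by (W) below. The use of rationally connected spaces of sections follows de Jong, He and Starr [JHS].

Besides standard facts, we use three results.

**(M)** An integral complex local complete intersection has rational singularities if all its jet schemes are irreducible (Mustață [Mu]).

**(Z)** A normal projective complex variety with klt singularities and ample anticanonical divisor is rationally connected (Zhang [Zh]). Gorenstein rational singularities are klt.

**(W)** Let 𝒳 → ℙ¹ be a dominant morphism of smooth projective real varieties, with geometrically rationally connected generic fibre. If 𝒳(ℝ) → ℙ¹(ℝ) has a C^∞ section, then the morphism has an algebraic section over ℝ. This is Theorem 1 of Wu's recent preprint [Wu], combined with [BW, Proposition 2.3].

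## 2. Systems of quadrics

A *system* is a polynomial map P: V → W of degree at most 2 between complex vector spaces of dimensions N and m. Let Z be its zero scheme and b the symmetric bilinear map of its quadratic part. For λ ∈ W\*, put b_λ = λ∘b. The critical locus Crit(λP) is either empty or a translate of the radical of b_λ.

For a nonempty affine subspace A ⊂ V, put

U(A) = {λ ∈ W\* : λP is constant on A},  ν(A) = dim U(A).

Each λ ∈ U(A) satisfies rank b_λ ≤ 2 codim A.

Our systems come with a b-orthogonal decomposition V = ⊕V_i. A linear subspace is *split* if it is a sum of subspaces of the V_i.

**Lemma 3.** *Let f be a polynomial of degree at most 2 on V. Consider the set of λ for which Crit(f + λP) is nonempty of codimension r. If this set is nonempty, its dimension is at most ν(A) for one of these critical loci A.*

*Proof.* Take an arc λ(t) in the set, starting at a general point of a largest component. The critical loci form an affine bundle along the arc. If x(t) and y(t) are two sections, then f + λ(t)P takes the same value at both. Differentiating gives λ′(0)P(x(0)) = λ′(0)P(y(0)). So the tangent space lies in U(A). ∎

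Call P *sparse* if, for every r, the set of λ ≠ 0 with Crit(λP) nonempty of codimension r is empty or has dimension less than r/2.

**Lemma 4.** *If P is sparse, then Z is irreducible of dimension N − m.*

*Proof.* Spread out and specialize to a finite field of odd characteristic, preserving the relevant dimensions and geometric components. For a nontrivial additive character ψ of an extension 𝔽_Q,

#Z(𝔽_Q) = Q^{−m} Σ_λ Σ_x ψ(λP(x)).

The inner sum vanishes if λP has no critical point. Otherwise its absolute value is Q^{N−r/2}, where r = rank b_λ. Hence #Z(𝔽_Q) = Q^{N−m}(1 + O(Q^{−1/2})). Every component has dimension at least N − m, so the Lang–Weil estimates give the result. ∎

The next proof applies this count to jets, as in work of Glas and Hase-Liu. Its real part is a variant of Agrachev's method for real quadrics.

**Proposition 5.** *Let α > 2 and m ≥ 1, and consider the inequality*

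ν(A) ≤ (codim A)/α.  (∗)

1. *Suppose (∗) holds for every nonempty A of the form Crit(λ₁P|Crit(λ₀P)). Then Z is irreducible of dimension N − m, and P is a submersion at its general point.*
2. *Suppose P is homogeneous quadratic and (∗) holds for all split linear subspaces. Then (1) applies, Z is normal and integral, and its projectivization is rationally connected.*
3. *Suppose in addition that P is real, and that |sig b_λ| ≤ ε rank b_λ for all real λ, where ε < 1 − 2/α. In case (1), P is a submersion at some point of Z(ℝ). In case (2), these points form a connected set.*

*Proof.* The j-th jet scheme of Z is the zero scheme of the induced system V[s]/s^{j+1} → W[s]/s^{j+1}. A functional on the target has the form

w ↦ coefficient of s^j in (λ₀ + … + λ_j s^j)w.

Put Q(s) = Σ b_{λ_a}s^a. Let A_a be the space of values x(0) of solutions of Q(s)x(s) ≡ 0 mod s^{a+1}, and let A_{−1} = V. The space A_a is split and depends only on λ₀,…,λ_a.

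Diagonalize Q(s) over ℂ[[s]], with entries s^{e_i}, where e_i ≤ ∞. Then codim A_a = #{i : e_i ≤ a}. So the quadratic form attached to our functional has rank

Σ_i max(j + 1 − e_i, 0) = Σ_{a=0}^{j} codim A_a.  (2.1)

(1) Take j = 1. The functional gives the polynomial λ₀(DP_x y) + λ₁P(x). If it has a critical point, then Crit(λ₀P) and Crit(λ₁P|Crit(λ₀P)) are nonempty translates of A₀ and A₁.

Fix their codimensions. Apply Lemma 3 first to λ₀, and then to λ₁ with λ₀ fixed. By (∗) and (2.1), the functionals of rank r having a critical point form a set of dimension at most r/α. Rank zero forces the functional to vanish, since U(V) = 0.

Thus P and its first jet system are sparse. By Lemma 4, Z is irreducible of dimension N − m and its first jet scheme has dimension 2(N − m). So the general tangent space of Z has dimension N − m.

(2) Fix λ₀,…,λ_{a−1}. For x, y ∈ A_{a−1}, choose lifts killed by Q(s) modulo s^a, and take the coefficient of s^a in y(s)ᵀQ(s)x(s). This defines a symmetric form on A_{a−1}. By the diagonalization, its radical is A_a. It equals the restriction of b_{λ_a} plus a form independent of λ_a.

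By Lemma 3, once codim A_a is prescribed, λ_a varies in dimension at most (codim A_a)/α. By (2.1), all jet systems are sparse, so all jet schemes are irreducible.

By (1), Z is a generically reduced complete intersection, hence integral. By (M) it has rational singularities, and in particular is normal. Taking A = 0 in (∗) gives N > 2m. The projectivization is therefore Fano, and (Z) applies.

(3) Work with real points and compactly supported cohomology with coefficients ℤ/2. Let

Ω = {(x,λ) ∈ V × W\* : λP(x) ≥ 0}.

Over x ∉ Z the fibre is a closed half-space, for which H_c vanishes. Hence H_c^N(Ω) = H_c^{N−m}(Z(ℝ)).

Now project to W\*. If λP has no critical point, the fibre is homeomorphic to a closed half-space. Otherwise λP = |v|² − |w|² − c in suitable affine coordinates, where w has i = i(λ) components.

- If c > 0, the fibre is empty or a product with [0,∞), so H_c vanishes.
- If c ≤ 0, forgetting w is a proper map onto ℝ^{N−i} with contractible fibres. So H_c is concentrated in degree N − i.

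The nonzero λ of rank r with a critical point form a set of dimension at most r/α < (1 − ε)r/2 ≤ i. Stratifying, we see that the part of Ω over λ ≠ 0 has no H_c in degrees ≥ N. The fibre over 0 is V. Therefore H_c^{N−m}(Z(ℝ)) = ℤ/2.

It follows that Z(ℝ) has dimension N − m, so it meets the submersion locus. In case (2), the complement of that locus in Z has codimension at least 2. Removing it does not change H_c^{N−m}, so the real submersion locus is connected. ∎

## 3. Lattices

Let q = ⟨a₁,…,a_n⟩ be torsion, with n > 2^d. We may assume that K is finitely generated and d ≥ 1. By the Tsen–Lang theorem we may also assume that −1 is not a square in K.

Choose a smooth projective model X of K on which all div(a_i) are supported on a strict normal crossings divisor ⋃D_ρ. The variety X is geometrically integral. Write

div(a_i) = 2Δ_i + Σ_ρ χ_{iρ}D_ρ,  χ_{iρ} ∈ {0,1}.

For a set σ of indices, let D_σ be the intersection of the D_ρ with ρ ∈ σ, and put D_∅ = X. For y ∈ X, put σ(y) = {ρ : y ∈ D_ρ}.

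Take nonzero monomial ideals I₁,…,I_n in variables s_ρ, and put J = Σ s^{χ_i}I_i². A superscript σ means that s_ρ is set to 1 for ρ ∉ σ. We always require the symmetry

I_i^σ = I_{i′}^σ whenever χ_i and χ_{i′} agree on σ.  (3.1)

Substituting local equations of the D_ρ for the s_ρ gives coherent sheaves

𝓔 = ⊕ I_i·𝒪(Δ_i) ⊂ Kⁿ,  𝓦 = J·𝒪 ⊂ K.

We call (𝓔,𝓦) a *monomial pair*. At any scheme point y, after rescaling the coordinates,

q = Σ c_i s^{χ_i}x_i²,  x_i ∈ I_i𝒪_y,  c_i ∈ 𝒪_y^×.  (3.2)

Here only the s_ρ with ρ ∈ σ(y) occur. Group the indices i into *classes at y* according to the restriction of χ_i to σ(y).

**For each class, the residue form ⟨c_i(y)⟩ is torsion over the residue field of y.** Indeed, an ordering of that field lifts to an ordering of K with arbitrarily prescribed signs of the local parameters s_ρ. The signature of q vanishes for all these choices. By independence of characters, the signature of each residue form vanishes.

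By a *pair* we mean either a monomial pair or a modification of one at a single real point p. In a modification, 𝓔 is replaced by 𝓔′ = 𝔪_p^a𝓔. The sheaf 𝓦 is replaced by a coherent subsheaf that agrees with it off p and contains b(𝓔′,𝓔′).

Embed X in ℙ^μ by the complete linear system of the cube of a very ample bundle. Let S be the polynomial ring of ℙ^μ. For a pair, put

E = ⊕_{k≥0} H⁰(𝓔(k)),  G = ⊕_{k≥0} H⁰(𝓦(k)).

We extend scalars to ℂ when appropriate. For a linear subspace L ⊂ ℙ^μ with ideal I_L, put E_k(L) = (E/I_L E)_k, and define G_k(L) likewise. The form q gives a homogeneous system

P_L: E_k(L) → G_{2k}(L),

whose source is decomposed according to i = 1,…,n.

## 4. The subspace inequality

We shall choose the I_i so that hyperplane sections satisfy (∗). Fix rational numbers α₀,…,α_{d−1} with

α₀ = n,  α_j < α_{j−1}/2,  α_{d−1} > 2.

This is possible precisely because n > 2^d. Note that α_j > 2^{d−j}.

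We use the following consequence of the boundedness of Castelnuovo–Mumford regularity.

**(U)** Fix a finitely generated graded S-module T and an integer c. There is k₀ such that, for every ideal 𝔞 generated in degrees ≤ c, the module T/𝔞T agrees in degrees ≥ k₀ with the module of sections of its sheaf.

The next lemma is a linear version of the bounds of Macaulay and Green.

**Lemma 6.** *Let T be a graded S-module, finitely generated in degrees ≤ e. For j > e and a general linear form ℓ,*

dim(T_j/ℓT_{j−1}) ≤ (μ/(j − e + μ)) dim T_j.

*In particular, dim T_j ≤ (1 + μ/(j − e)) dim T_{j−1}.*

*Proof.* Present T as a quotient of F = ⊕S(−e_i), with e_i ≤ e. Give the summands of F_j unitarily invariant metrics. Let Π be the orthogonal projector onto the complement of ker(F_j → T_j), and Π_ℓ the projector onto ℓF_{j−1}.

By Schur's lemma, the average of Π_ℓ over unit vectors ℓ is the scalar (j − e_i)/(j − e_i + μ) on the i-th summand. Moreover dim ℓT_{j−1} = rank(ΠΠ_ℓ) ≥ tr(ΠΠ_ℓ). So the bound holds for some ℓ, and hence for general ℓ. ∎

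**Lemma 7.** *Fix a pair and an integer r. The following holds for all large k, uniformly in L. Let U ⊂ G_{2k}(L)\* be a subspace of dimension ≤ r, with rank b_λ ≤ r for all λ ∈ U. Then there is a finite union Γ of infinitesimal neighbourhoods of points in X ∩ L such that*

E_k(L) → 𝓔|_Γ and G_{2k}(L) → 𝓦|_Γ

*are surjective, and every λ ∈ U factors through the second map.*

*Proof.* Regard λ as a functional on G_{2k}. Let T be the graded quotient of G in which w ∈ G_j is zero exactly when λ(S_{2k−j}w) = 0.

Suppose E is generated in degrees ≤ e. The span of b(E_k,E_e) has bounded codimension in G_{k+e}, because 𝓦/b(𝓔,𝓔) has finite support. If x lies in the radical of b_λ, then b(x,E_e) vanishes in T. Hence dim T_{k+e} ≤ r′, for some r′ independent of k, L and λ.

By Lemma 6 there is j₀ with the following property. A graded quotient of G or S that has dimension ≤ r′ in some degree ≥ j₀ has dimension ≤ r′ in all higher degrees. For large k we get dim T_{2k−j₀} ≤ r′.

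So the pairing S_{j₀} × G_{2k−j₀} → ℂ defined by λ has rank ≤ r′. Its left kernel generates an ideal 𝔞 that defines a subscheme of L of length ≤ r′. Since λ kills (𝔞G)_{2k}, it factors through that subscheme, by (U).

Do this for a basis of U. Enlarge the resulting subschemes to neighbourhoods of bounded order of a bounded number of points. Their union Γ is cut out in bounded degree, so (U) gives the surjectivity. ∎

For |σ| ≤ d − 1, consider the following condition.

**(L_σ)** For all monomial ideals I′_i ⊂ I_i^σ of finite colength in I_i^σ,

Σ_i length(I_i^σ/I′_i) ≥ α_{|σ|} length(J^σ/J′),  where J′ = Σ s^{χ_i}(I′_i)².

Here only the variables indexed by σ occur. Condition (L_∅) holds because α₀ = n.

Suppose (L_σ) holds and |σ| ≤ j ≤ d − 1. Let R be a complex polynomial ring in j variables, among them the s_ρ for ρ ∈ σ, and let 𝔪 be the ideal of the origin. We call

Σ s^{χ_i}x_i² : ⊕ I_i^σR/𝔪^c I_i^σR → J^σR/𝔪^c J^σR

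a *local system in j variables*.

**Lemma 8.** *A finite direct sum of local systems in j variables satisfies ν(A) ≤ (codim A)/α_j for all split linear subspaces A.*

*Proof.* Consider the pairs (A,U) of fixed dimensions, with A split and U annihilating b(A,A). They form a projective variety.

For each local summand, the units g of R/𝔪^c act by g on the source and by g² on the target. The torus that scales the variables also acts. Together these give a connected solvable group preserving our variety. By Borel's fixed point theorem we may assume that A is invariant. It is then a sum of monomial submodules of the individual summands.

If j = |σ|, the inequality is now (L_σ). Each additional variable z costs at most a factor 2. Indeed, write I′_i = ⊕_a I′_{i,a}z^a and J′_a = Σ s^{χ_i}(I′_{i,a})². Then J′ contains both J′_a z^{2a} and J′_a z^{2a+1}, so its colength is at most twice the sum of the colengths of the J′_a. Finally, α_j ≤ α_{|σ|}/2^{j−|σ|}. ∎

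Call a complex point y ∈ X ∩ L *regular* if the following three conditions hold:

- L is transverse to D_{σ(y)} at y;
- the pair is unmodified at y;
- condition (L_{σ(y)}) holds.

Suppose L has codimension d − j. Then the restriction of the pair to an infinitesimal neighbourhood of a regular point in X ∩ L is a local system in j variables. To see this, use transversality and take square roots of the units in (3.2).

**Proposition 9.** *Fix a pair and 0 ≤ j ≤ d − 1. There are k₀, C and α′ > α_j such that the following holds for all k ≥ k₀, all L of codimension d − j, and all split linear A ⊂ E_k(L).*

*(a) If all but finitely many points of X ∩ L are regular, then ν(A) ≤ (codim A)/α′ + C.*

*(b) If all points are regular, then ν(A) ≤ (codim A)/α_j.*

*Proof.* First, (a) implies (b) for the same j. This is clear when codim A exceeds a fixed constant. Otherwise U(A) has bounded dimension and consists of functionals of bounded rank. By Lemma 7 it factors through a sum of local systems. The image of A there is split, of codimension at most codim A, so Lemma 8 applies.

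For j = 0, the scheme X ∩ L is finite, so dim G_{2k}(L) is bounded by (U). This gives (a).

It remains to deduce (a) for j from (b) for j − 1. Given A, let H ⊂ G_{2k}(L) be the span of b(A,A), so that ν(A) = codim H. Choose a general linear form ℓ and put L′ = L ∩ {ℓ = 0}. By Bertini's theorem, every point of X ∩ L′ is regular. Define

- A_a ⊂ E_{k−a}(L′) as the image of {x ∈ E_{k−a}(L) : ℓ^a x ∈ A};
- H_c ⊂ G_{2k−c}(L′) as the image of {w ∈ G_{2k−c}(L) : ℓ^c w ∈ H}.

The A_a are split. For a fixed large e, filtering by powers of ℓ gives

Σ_{a=0}^{k−e} codim A_a ≤ codim A,

codim H ≤ Σ_{c=0}^{2k−2e} codim H_c + dim G_{2e−1}.

Since b(A_a,A_a) ⊂ H_{2a}, induction gives codim H_{2a} ≤ (codim A_a)/α_{j−1}.

For the odd layers we claim that S₁H_{c+1} ⊂ H_c. As ℓ varies in a dense open set, the spaces {w : ℓ^{c+1}w ∈ H} form a vector bundle. Differentiate a local section w in the direction ℓ̇ ∈ S₁. This gives

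ℓ^c((c + 1)ℓ̇w + ℓẇ) ∈ H,

which proves the claim.

Apply Lemma 6 to the quotient of G/I_{L′}G by the submodule generated by H_{2a}. Together with the claim, it gives codim H_{2a−1} ≤ (1 + η) codim H_{2a}, where η → 0 as e → ∞. Therefore

ν(A) ≤ ((2 + η)/α_{j−1}) codim A + dim G_{2e−1}.

Choose e so large that α_{j−1}/(2 + η) > α_j. ∎

**Proposition 10.** *The ideals I_i can be chosen so that (L_σ) holds whenever D_σ ≠ ∅ and |σ| ≤ d − 1.*

*Proof.* Start with I_i = (1), and treat the sets σ in order of increasing size. Let |σ| = j ≥ 1, and take a general L of codimension d − j. The points of X ∩ L are regular, except possibly for the finitely many that lie on j branches. One of these points, y, has σ(y) = σ.

Given ideals I′_i as in (L_σ), apply Proposition 9(a), for large k, to the sections whose germs at y lie in ⊕I′_i. This gives

length(J^σ/J′) − α_j^{−1} Σ length(I_i^σ/I′_i) ≤ C,

with C independent of the I′_i. As α_j is rational, the left side attains a maximum.

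Take a maximizer. Within each class at y, replace all the I′_i by one of smallest colength. This does not decrease the left side, so we obtain a symmetric maximizer.

Now replace I_i by its intersection with the ideal generated by I′_i. This leaves I_i^τ unchanged unless τ ⊃ σ, and it preserves (3.1). The new I_i^σ is I′_i. Maximality and additivity of length give (L_σ). ∎

Fix these ideals from now on, and put α = α_{d−1} > 2.

## 5. Signatures

**Proposition 11.** *Fix a pair and ε > 0. For all large k and all real λ ∈ G_{2k}\*, we have |sig b_λ| ≤ ε rank b_λ.*

The bound then holds for P_L for all real L simultaneously.

*Proof.* Suppose there is a sequence of counterexamples with k → ∞, of ranks r > 0. For each of them put

M_j = E_j/{x : λb(x,E_{2k−j}) = 0}.

These spaces form a graded quotient of E, with dim M_k = r and dim M_{k+c} = dim M_{k−c}.

Choose one real linear form ℓ that satisfies Lemma 6 for all these countably many modules. For fixed c, that lemma gives

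dim M_{k+c} ≤ (1 + o(1))r and dim M_{k−c} ≥ (1 − o(1))r.

Hence, for j − k fixed, the map ℓ: M_{j−1} → M_j has kernel and cokernel of dimension o(r).

Fix a nonprincipal ultrafilter. Consider the abelian category of sequences of real vector spaces of dimension O(r), modulo the Serre subcategory of sequences with lim(dim/r) = 0. Let **M** be the object (M_k). Its subobjects have a dimension and a signature, defined as the limits of the usual ones divided by r. Passing to a subobject changes the signature by at most the codimension. We shall show that sig **M** = 0, which is a contradiction.

Let B be the coordinate ring of X ∖ {ℓ = 0}. Let θ be an endomorphism of 𝓔^{⊕h} over this open set that has an adjoint θ\* with respect to h copies of q. For large c, both ℓ^cθ and ℓ^cθ\* preserve E^{⊕h}, so they induce maps on the quotients M_j^{⊕h}. Since ℓ is invertible in our category, θ acts on **M**^h, compatibly with products and adjoints. In particular B acts on **M** by self-adjoint maps.

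For an ideal 𝔞 ⊂ B, let **M**[𝔞] be the subobject killed by 𝔞. We claim that its signature is zero. The case 𝔞 = 0 then finishes the proof.

Otherwise choose 𝔞 maximal among the counterexamples, and let 𝔭 be a minimal prime over it. The residue forms at 𝔭 are torsion. So, for some h, the sum of h copies of each is isometric to its own negative. These isometries lift to the Artin local ring (B/𝔞)_𝔭.

By (3.1) and (3.2), matrices over B_𝔭 that preserve the classes act on 𝓔_𝔭^{⊕h} and have adjoints. Lift the isometries to such matrices and clear denominators. We obtain f ∈ B ∖ 𝔭 and θ as above, such that θ\*θ + f² is an 𝔞-linear combination of endomorphisms with adjoints. Thus

θ\*θ = −f² on **N**^h, where **N** = **M**[𝔞].

The dimensions of f^e**N** decrease to a limit. Let δ_e → 0 be their excess over that limit.

The subobjects f^e**N** and **M**[𝔞 + (f^e)] are orthogonal. Their dimensions add up to dim **N**, and their intersection has dimension at most δ_e. The second has signature zero, by maximality of 𝔞. Hence

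|sig **N** − sig f^e**N**| ≤ δ_e.

On (f^e**N**)^h, the endomorphisms θ and f have kernels of dimension at most hδ_e. Their images have opposite signatures, because θ\*θ = −f². Hence |sig f^e**N**| ≤ δ_e. Letting e → ∞ gives sig **N** = 0, contrary to the choice of 𝔞. ∎

## 6. Proof of Theorem 1

### The pencil

Our embedding separates first-order jets at any two points. So the hyperplanes that fail to be transverse to the strata D_σ at two different points form a set of codimension at least 2. A general real pencil L_t = {ℓ_t = 0} therefore has these properties:

- its axis is transverse to all strata;
- all but finitely many members are transverse to all strata;
- each remaining member, called *special*, fails at exactly one point, which is off the axis.

For a real special member, that point is real by uniqueness.

For large k, the spaces E_k(L_t) and G_{2k}(L_t) form real vector bundles over ℙ¹, since E and G are torsion-free. Write P_t = P_{L_t}, and let Z_t be its projective zero scheme.

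Fix 0 < ε < 1 − 2/α. Propositions 5, 9(b) and 11 give the following for all large k, simultaneously for all nonspecial t.

- The scheme Z_t is integral and rationally connected.
- If t is real, the smooth real locus of Z_t is nonempty and connected.

### Special real members

A separate argument is needed here. For example, the five Clifford matrices of [DG, §5] define the Hopf map P: ℝ⁸ → ℝ⁵, for which all signatures vanish. Yet P(x) + tP(y), a system of five quadrics in sixteen variables, has no nontrivial zero over ℝ((t)).

**Lemma 12.** *For p ∈ X(ℝ), there is x₀ in the completed stalk 𝓔̂_p such that q(x₀) = 0 and J₀ = b(x₀,𝓔̂_p) has finite colength in 𝓦̂_p.*

*Proof.* Identify the completed local ring with ℝ[[z₁,…,z_d]], with the s_ρ, ρ ∈ σ(p), among the coordinates. Each unit c_i in (3.2) is plus or minus a square, and each class contains equally many of each sign. By (3.1) we can pair the coordinates and write

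q = Σ_{i∈Λ} s^{χ_i}ξ_iη_i,  ξ_i, η_i ∈ I_i,  |Λ| = n/2.

Take η = 0, and let each ξ_i be a general real linear combination of the monomial generators of I_i. It suffices to show that Σ_{i∈Λ} s^{χ_i}ξ_iI_i equals J at every point y ∈ ℂ^d ∖ {0}.

Let τ be the set of ρ ∈ σ(p) with s_ρ(y) = 0. Then j = |τ| ≤ d − 1, and for fixed τ the point y varies in dimension d − j. By Nakayama's lemma, equality fails at y only if some nonzero λ ∈ (J/𝔪_yJ)\* kills all the s^{χ_i}ξ_iI_i.

If b_λ has rank r, this imposes r/2 linear conditions on ξ. By Lemmas 3 and 8, such λ form a cone of dimension δ with 1 ≤ δ ≤ r/α_j. So the bad ξ have codimension at least

r/2 − (δ − 1) − (d − j) ≥ α_j/2 − (d − j) > 2^{d−j−1} − (d − j) ≥ 0. ∎

**Proposition 13.** *Let t₀ be real and special. For all large k, there is a real-analytic family x(t) ∈ E_k(L_t) near t₀ such that P_t(x(t)) = 0, and P_t is a submersion at x(t) for t ≠ t₀.*

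*Proof.* Let p be the nontransverse point, with maximal ideal 𝔪. Take x₀ and J₀ from Lemma 12, and choose c with 𝔪^c𝓦̂_p ⊂ J₀. Put 𝓔′ = 𝔪^{c+1}𝓔. Let 𝓦′ agree with 𝓦 off p and have completed stalk 𝔪^{c+1}J₀ at p.

Then b(𝓔′,𝓔′) ⊂ 𝔪𝓦′ at p. For every germ x ∈ x₀ + 𝓔̂′_p, Nakayama's lemma gives

q(x) ∈ 𝓦̂′_p and b(x,𝓔̂′_p) = 𝓦̂′_p.  (6.1)

Trivialize 𝒪(1) near p. For large k, choose a real x₁ ∈ E_k with germ in x₀ + 𝓔̂′_p. Then v ↦ q(x₁ + v) induces a family of inhomogeneous systems

P′_t: E′_k(L_t) → G′_{2k}(L_t).

For t ≠ t₀ we have p ∉ L_t, so P′_t is identified with a translate of P_t. By the implicit function theorem, it suffices to find a real zero of P′ = P′_{t₀} at which P′ is a submersion.

Proposition 11 applies to the modified pair. By Proposition 5, it therefore suffices to check (∗) for

A = Crit(λ₁P′|Crit(λ₀P′)) ≠ ∅.

The direction space of A is split, and U(A) annihilates its products under b. If codim A exceeds a fixed constant, (∗) follows from Proposition 9(a).

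Otherwise U(A), which contains λ₀ and λ₁, has bounded dimension and consists of functionals of bounded rank. By Lemma 7 it factors through Γ_p ⊔ Γ′, where Γ_p is supported at p and Γ′ at regular points.

Let V″ be the space of sections vanishing on Γ′. It surjects onto 𝓔′|_{Γ_p}. By (6.1), if λ ∈ U(A) and λ∘DP′_v vanishes on V″ for some v, then λ has no component at p. We apply this observation three times.

1. It applies to λ₀. Hence V″ lies in the direction space of Crit(λ₀P′).
2. It then applies to λ₁. Hence V″ lies in the direction space of A.
3. It then applies to every λ ∈ U(A).

So U(A) factors through Γ′, and Lemma 8 gives (∗). ∎

### From the fixed circle to an isotropic vector

Fix k large enough for all the preceding statements. There are only finitely many special members, so this is possible.

Over the nonspecial parameters, the Z_t form an integral family. Let 𝒳 → ℙ¹ be a projective resolution of its closure that is an isomorphism over the smooth locus. Its generic fibre is geometrically rationally connected.

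Choose a nonempty finite set T ⊂ ℙ¹(ℝ), containing the real special values, outside which 𝒳 → ℙ¹ is smooth and 𝒳_t resolves Z_t. For real t ∉ T, the smooth real locus of Z_t is dense in 𝒳_t(ℝ). So 𝒳(ℝ) is a fibre bundle with nonempty connected fibres over each interval of ℙ¹(ℝ) ∖ T.

There is an analytic section near each point of T. At a nonspecial value it comes from a smooth real point of Z_t. At a special value, the family of Proposition 13 lifts to 𝒳 for t ≠ t₀ and extends across t₀ by properness. Since the fibres are connected, these local sections join to a C^∞ section over ℙ¹(ℝ).

By (W), 𝒳 has a section over ℝ. So the generic system P_t has a nontrivial zero over ℝ(t).

The generic member of the pencil is integral with function field K, and the restriction of 𝓔 to it is torsion-free. For large k, our zero is a nonzero section of that restriction twisted by 𝒪(k). At the generic point it gives a nonzero vector of Kⁿ on which q vanishes. This proves u(K) ≤ 2^d.

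For the classical lower bound, let K be finitely generated with d ≥ 1. Take a smooth closed point with residue field ℂ on a model of K. Choose local parameters z₁,…,z_d there with z₁ = 1 + g² for some g ∈ K. The form

⟨1,−z₁⟩ ⊗ … ⊗ ⟨1,−z_d⟩

is torsion, because z₁ is a sum of squares. It is anisotropic over ℂ((z₁))…((z_d)). Hence u(K) = 2^d. ∎

## 7. Proof of Proposition 2

We adapt Beraldo's minimum argument [Br]. We may assume that K is finitely generated. Let R = ⊕R_k be the homogeneous coordinate ring of a projective model, with Hilbert function H. Scale an anisotropic torsion form of dimension n so that its coefficients lie in R_a. It defines a map P: R_kⁿ → R_{2k+a} with no nontrivial zero.

For some h, the sum of h copies of the form has a totally isotropic subspace of dimension hn/2. Choose a basis of it with entries in some R_c. Then h copies of P vanish on a subspace of dimension (hn/2)H(k − c). So every b_λ has positive index at most nH(k) − (n/2)H(k − c).

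Choose Euclidean norms, and let x minimize |P|² on the unit sphere. Such a point exists over any real closed field. Put λ = ⟨P(x),·⟩. If b(x,w) = 0, the first- and second-order conditions at x give w ⊥ x and λP(w) ≥ |P(x)|²|w|².

Thus b_λ is positive definite on a subspace of dimension at least nH(k) − H(2k + a). It follows that (n/2)H(k − c) ≤ H(2k + a). Letting k → ∞ gives n ≤ 2^{d+1}. ∎

## References

[Be] O. Benoist, *The period-index problem for real surfaces*, Publ. Math. IHÉS 130 (2019), 63–110.

[Br] D. Beraldo, *Forms over nonreal function fields*, arXiv:2612.04301.

[BW] O. Benoist and O. Wittenberg, *The tight approximation property*, arXiv:1907.10859.

[DG] G. De Nittis and K. Gomi, *The cohomological nature of the Fu–Kane–Mele invariant*, J. Geom. Phys. 124 (2018).

[EL] R. Elman and T. Y. Lam, *Quadratic forms and the u-invariant I, II*, Math. Z. 131 (1973) and Invent. Math. 21 (1973).

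[JHS] A. J. de Jong, X. He and J. Starr, *Families of rationally simply connected varieties over surfaces and torsors for semisimple groups*, Publ. Math. IHÉS 114 (2011).

[La] T. Y. Lam, *Introduction to Quadratic Forms over Fields*, AMS, 2005.

[Mu] M. Mustață, *Jet schemes of locally complete intersection canonical singularities*, Invent. Math. 145 (2001).

[Pf] A. Pfister, *On quadratic forms and abelian varieties over function fields*, Contemp. Math. 8 (1982).

[Wu] P. Wu, *Approximation of sections over real curves*, arXiv:2611.41331.

[Zh] Q. Zhang, *Rational connectedness of log Q-Fano varieties*, J. Reine Angew. Math. 590 (2006).
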